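# The sharp smoothness barrier for the p-Poisson equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weimar showed that, for $p>2$, a right-hand side in $B^{\lambda-1}_{\mu,\infty}$ can limit the smoothness of a solution of the $p$-Poisson equation to about $1+\lambda/(p-1)$, at every integrability. We find an explicit $\mu_*(p)>1$ such that this exponent is optimal for all $\lambda\in(0,1)$ if and only if $\mu\ge\mu_*$. For $\mu<\mu_*$ and small $\lambda$ we construct strictly rougher solutions, and we determine the optimal exponent to leading order as $\lambda\to0$. We also remove the $\varepsilon$ from Weimar's theorem and find the exact fine index. The optimality proof determines, apart from the endpoint, the critical exponent in the Iwaniec–Sbordone problem on very weak solutions for $p>2$.

## 1. Introduction

Throughout, $d\ge2$, $p>2$, $m=p-1$, $p'=p/m$ and $A(\xi)=|\xi|^{p-2}\xi$. A *solution* is a function $u\in W^{1,p}_{\rm loc}(\Omega)$, with $\Omega\subset\mathbb R^d$ open, such that
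$$-\operatorname{div}A(\nabla u)=f .$$
For $0<\lambda<1$ and $1\le\mu\le\infty$, let $\mathfrak s(\lambda,\mu)$ be the supremum of all $s$ with the following property: for some $\rho\in(0,\infty]$, every solution with $f\in B^{\lambda-1}_{\mu,\infty,\rm loc}$ lies in $B^{1+s}_{\rho,\infty,\rm loc}$.

### Previous results

**Counterexamples.** For $\mu>1$, Weimar's main theorem [W] gives compactly supported solutions with $f\in B^{\lambda-1}_{\mu,\infty}\cap W^{-1,p'}$ whose $L^\rho$-smoothness is within $\varepsilon$ of $1+\lambda/m$. Thus $\mathfrak s(\lambda,\mu)\le\lambda/m$. We know of no smaller upper bound. Weimar also suggested that, in some range of parameters, the flux $A(\nabla u)$ has exactly one more derivative than $f$.

**Shift theorems.** Savaré [Sa] obtained the exponent $\lambda/m$ for $\mu=p'$ and $\lambda<1/p'$. Balci, Diening and Weimar [BDW] proved the gain for the flux when $d=2$ and $2(1/\mu-1/p')_+<\lambda<1$. For $d\ge3$ they need $\lambda$ to be small. The first-order theory, with $f$ in a Lebesgue space or a measure, is due to Cianchi–Maz'ya [CM], Avelin–Kuusi–Mingione [AKM] and De Filippis–Kuusi–Mingione [DKM]. Kim [K] found sharp Besov conditions on $f$ for $W^{1,2}$ regularity of powers of $\nabla u$.

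**Very weak solutions.** Iwaniec–Sbordone [IS] and Lewis [Le] proved that distributional $p$-harmonic functions in $W^{1,q}$ have locally finite energy if $q$ is close enough to $p$. The conjecture that $q>p-1$ suffices was disproved by Colombo–Tione [CT]; see also [KMSX]. Schikorra [Sc] deduced that the Calderón–Zygmund estimate fails for small $q$. To our knowledge the critical exponent was unknown.

### New results

Define
$$q_*=\max_{0\le t\le1}\Big(\frac t{1+t}+\frac m{1+t^m}\Big),\qquad \mu_*=\frac{q_*}m,\qquad \vartheta_*(\mu)=\frac{1/\mu_*-1/p'}{1/\mu-1/p'} .\tag{1}$$
The bracket equals $m$ at $t=0$, exceeds $m$ for small $t>0$, and is less than $m$ at $t=1$. So the maximum is attained at some $t\in(0,1)$, **which we fix**, and $1<\mu_*<p'$.

**Theorem 1.**

**(a)** Let $1\le\mu<\mu_*$ and $\vartheta_*(\mu)<\vartheta<1$. There is $\lambda_0>0$ such that for each $\lambda\in(0,\lambda_0)$ there is a solution $u\in W^{1,p}(\mathbb R^d)$, supported in any prescribed ball, with $f\in B^{\lambda-1}_{\mu,r}\cap W^{-1,p'}$ for all $0<r\le\infty$, and
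$$u\notin B^{1+\vartheta\lambda/m}_{\rho,\infty},\qquad A(\nabla u)\notin B^{\vartheta\lambda}_{\rho,\infty}\qquad\text{for all }0<\rho\le\infty .$$

**(b)** Let $\mu>\mu_*$, $0<\lambda<1$, $\lambda\mu\le2$ and $0<r\le\infty$. Every solution with $f\in B^{\lambda-1}_{\mu,r,\rm loc}$ satisfies $A(\nabla u)\in B^\lambda_{\mu,r,\rm loc}$ and $u\in B^{1+\lambda/m}_{m\mu,mr,\rm loc}$.

**(c)** Let $1\le\mu\le\mu_*$, $0<\lambda<1$ and $0<\vartheta<\vartheta_*(\mu)$. Every solution with $f\in B^{\lambda-1}_{\mu,\infty,\rm loc}$ lies in $B^{1+\vartheta\lambda/m}_{q_*,\infty,\rm loc}$.

Local Besov spaces shrink as $\mu$ grows. Together with Weimar's upper bound, the theorem therefore gives
$$\mathfrak s(\lambda,\mu)=\frac\lambda{p-1}\quad(\mu\ge\mu_*),\qquad\qquad \lim_{\lambda\to0}\frac{\mathfrak s(\lambda,\mu)}{\lambda/(p-1)}=\vartheta_*(\mu)<1\quad(\mu<\mu_*).$$
For $p=3$ one finds $\mu_*\approx1.045$ and $\vartheta_*(1)\approx0.871$. As $p\to\infty$, $q_*=p-\frac12+o(1)$ and $\vartheta_*(1)\to\frac12$.

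The next theorem, with $r=\infty$, removes the $\varepsilon$ from Weimar's theorem and extends it to all $\lambda>0$.

**Theorem 2.** Let $\lambda>0$, $1\le\mu\le\infty$ and $0<r\le\infty$. There is a compactly supported Lipschitz solution with $f\in B^{\lambda-1}_{\mu,r}$ such that, for all $s>0$, $1\le\rho\le\infty$ and $0<\tilde r\le\infty$, we have $u\in B^{1+s}_{\rho,\tilde r}$ if and only if
$$s<\frac\lambda m,\qquad\text{or}\qquad s=\frac\lambda m\ \text{ and }\ \frac1{\tilde r}\le\frac1\rho+\frac1m\Big(\frac1r-\frac1\mu\Big).\tag{2}$$
Likewise, $A(\nabla u)\in B^s_{\rho,\tilde r}$ if and only if (2) holds with $m$ replaced by $1$.

Conversely, under the hypotheses of Theorem 1(b), *every* solution lies in $B^{1+s}_{\rho,\tilde r,\rm loc}$ whenever $1\le\rho\le m\mu$ and (2) holds.

The positive statements rest on the following result.

**Theorem 3.** Let $q_*<q<p$, and let $\operatorname{div}A(\nabla u)=\operatorname{div}F$ in distributions.

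**(a)** If $\nabla u\in L^q(\mathbb R^d)$ and $F\in L^{q/m}(\mathbb R^d)$, then $\int|\nabla u|^q\le C\int|F|^{q/m}$.

**(b)** If $u\in W^{1,q}_{\rm loc}(\Omega)$ and $F\in L^{p'}_{\rm loc}(\Omega)$, then $u\in W^{1,p}_{\rm loc}(\Omega)$.

Both statements fail for every $q\in(m,q_*)$.

The failure below $q_*$ is essentially that of [CT, KMSX]. The new assertion is that (a) and (b) hold all the way down to $q_*$.

We do not determine $\mathfrak s(\lambda,\mu)$ for fixed $\lambda$ when $\mu<\mu_*$. We also do not treat $q=q_*$ in Theorem 3, or the gain for the flux when $\lambda\mu>2$.

**Sources of the methods.** Section 2 uses Faraco's staircase laminates in the form found in [CT, KMSX], which is the source of the expression in (1). Fractional regularity of convex integration schemes was studied in [RZZ].

Section 3 was prompted by the solution [A] of Iwaniec's conjecture on the Beurling–Ahlfors transform. We do not use that work and have not compared its proof with ours. Replacing the Calderón–Zygmund decomposition by an obstacle problem is a known idea. It appears in [DKM] and, as we recall, in work of Ouyang, Spector and Stockdale on Riesz transforms. We claim no novelty for the single truncation in Lemma 7. Our contribution there is its iteration with different scalings for the gradient and the flux.

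Section 4 uses the degenerate/nondegenerate alternative, as in [AKM, BDW]. Lemma 15 is related to Mironescu's work [M] on subunitary powers.

### Standard facts

**(F1)** We use the usual embeddings and difference characterizations of Besov spaces [T]. Locally, $u\in B^{1+s}_{\rho,r}$ if and only if $\nabla u\in B^s_{\rho,r}$. Also locally, $f\in B^{\lambda-1}_{\mu,r}$ if and only if $f=-\operatorname{div}F$ with $F\in B^\lambda_{\mu,r}$. Convolution with an exponentially decaying sequence is bounded on every $\ell^r$, $0<r\le\infty$.

**(F2)** (Local means [R].) Let $s>0$ and $0<\rho,r\le\infty$. Let $\psi\in C_c^\infty$ have vanishing moments up to order $\lfloor s\rfloor$, and put $\psi_j=2^{jd}\psi(2^j\cdot)$. If $g\in B^s_{\rho,r}$, then $(2^{js}\|\psi_j*g\|_\rho)_{j\ge0}\in\ell^r$.

**(F3)** $|A(\xi)-A(\zeta)|\asymp(|\xi|+|\zeta|)^{m-1}|\xi-\zeta|$, and $(A(\xi)-A(\zeta))\cdot(\xi-\zeta)\ge c|\xi-\zeta|^p$.

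**(F4)** ([G].) Let $1<\nu<\infty$. On a ball $B$, the Bogovskiĭ operator $\mathcal B$ is a bounded linear right inverse of the divergence, from mean-zero $L^\nu(B)$ to $W_0^{1,\nu}(B)$. In $L^\nu(\mathbb R^d)$, gradients of test functions are dense among curl-free fields, and divergence-free test fields are dense among divergence-free fields.

**(F5)** ([D, Li].) There is $\beta_0\in(0,1)$ such that every $p$-harmonic $v$ in $B_1$ satisfies
$$\|\nabla v\|_{C^{\beta_0}(B_{7/8})}+\big\|\nabla(|\nabla v|^{(p-2)/2}\nabla v)\big\|_{L^2(B_{3/4})}^{2/p}\le C\|\nabla v\|_{L^m(B_1)} .$$
Moreover, $v$ is smooth where $\nabla v\ne0$.

**An arrangement of cubes.** Cubes are open and axis-parallel, $\ell$ denotes side length, and $I=(-\frac12,\frac12)^d$. For large $j$, fix finite sets $\Lambda_j\subset\mathbb Z^d$ such that all the cubes $2^{-j}(k+I)$, $k\in\Lambda_j$, are pairwise disjoint and lie in a compact subset of the prescribed ball, with
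$$v_j:=2^{-jd}\,\#\Lambda_j\asymp\frac1{j\log^2j}.$$
To do this, place the generations in disjoint parallel slabs of these summable thicknesses.

## 2. Proof of Theorem 1(a)

**Lemma 4.** Given $a,\eta>0$, the following holds for all sufficiently small $\gamma>0$. For every cube $K$ and unit vector $e$ there are a Lipschitz function $\varphi$ vanishing outside $K$ and disjoint cubes $K_i\subset K$ such that:

- $\nabla\varphi=e$ a.e. on $K\setminus\bigcup K_i$;
- on each $K_i$, $\nabla\varphi$ is a constant of length $a$;
- $\sum\ell(K_i)^{d-\gamma}\le\frac{1+\eta}{1+a}\,\ell(K)^{d-\gamma}$.

*Proof.* By scaling, let $K=(0,1)^d$. Let $h:\mathbb R\to[0,1]$ be the 1-periodic sawtooth with $h(0)=0$, slope $1$ on $(0,\frac a{1+a})$ and slope $-a$ on $(\frac a{1+a},1)$. Put
$$\varphi(x)=\min\{\varepsilon h(x\cdot e/\varepsilon),\ a\operatorname{dist}(x,\mathbb R^d\setminus K)\}.$$
The part of $K$ where $\nabla\varphi\neq e$ has measure at most $\frac1{1+a}+C(d,a)\varepsilon$. Fix $\varepsilon$ so that this is at most $\frac{1+\eta/2}{1+a}$.

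Finitely many hyperplanes, whose number is bounded independently of $e$, cut $K$ into cells on which $\varphi$ is affine. Let the $K_i$ be the maximal dyadic cubes in the cells where $\nabla\varphi\ne e$. The parent of such a cube meets one of the hyperplanes. So at most $C2^{k(d-1)}$ of them have side $2^{-k}$, and $\sum\ell(K_i)^{d-1/2}\le C$. Hölder's inequality gives
$$\sum\ell(K_i)^{d-\gamma}\le\Big(\frac{1+\eta/2}{1+a}\Big)^{1-2\gamma}C^{2\gamma},$$
which suffices for small $\gamma$. ∎

Say that $(P,Q)\in\mathbb R^d\times\mathbb R^d$ has *level* $\tau$ if $|P|\le t\tau$ and $|Q|\le\tau^m$.

**Lemma 5.** Let $m<q<q_*$. There are $\kappa>1$ and $\gamma\in(0,\frac12)$ with the following property. Let $K$ be a cube and let $(P,Q)$ have level $\tau$. Then there are a Lipschitz function $w$ and a bounded divergence-free field $W$ on $\mathbb R^d$, both vanishing outside $K$, and disjoint cubes $K_i\subset K$, such that $(\tilde P,\tilde Q)=(P+\nabla w,Q+W)$ satisfies:

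- $|\tilde P|\le\kappa\tau$ and $\tilde Q=A(\tilde P)$ a.e. on $K\setminus\bigcup K_i$;
- on each $K_i$, $(\tilde P,\tilde Q)$ is a constant of level $\kappa\tau$;
- $\sum\ell(K_i)^{d-\gamma}\le\kappa^{-q}\ell(K)^{d-\gamma}$.

*Proof.* Put
$$a=\frac{(\kappa-1)t}{1+t},\qquad b=\frac{\kappa^m-1}{1+(t\kappa)^m}.$$
As $\kappa\downarrow1$, $\log((1+a)(1+b))/\log\kappa\to q_*$. Fix $\kappa$ and $\eta>0$ with $(1+\eta)^2\kappa^q\le(1+a)(1+b)$.

First write $A^{-1}(Q)-P=se$ with $|e|=1$ and $0\le s\le(1+t)\tau$. Take $w=s\varphi$, with $\varphi$ from Lemma 4 for the parameter $a$. Off the resulting cubes, $A(P+\nabla w)=Q$. On each of them, $P'=P+\nabla w$ is constant and
$$|P'|\le t\tau+a(1+t)\tau=t\kappa\tau .$$

On each such cube put $\zeta=A(P')-Q$, choose a unit vector $e'\perp\zeta$, and let $J=\zeta\otimes e'-e'\otimes\zeta$. Then $Je'=\zeta$, and $J$ has operator norm $|\zeta|$. Take $W=J\nabla\varphi'$, with $\varphi'$ from Lemma 4 for this cube, the vector $e'$ and the parameter $b$. This field is divergence-free because $J$ is antisymmetric. Off the new cubes, $Q+W=A(P')$. On them,
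$$|Q+W|\le\tau^m+b(1+(t\kappa)^m)\tau^m=(\kappa\tau)^m .$$
These fields are uniformly bounded and live on disjoint cubes, so their sum is divergence-free. The two bounds from Lemma 4 multiply to give the last assertion. ∎

**Proposition 6.** Let $q,\kappa,\gamma$ be as in Lemma 5. For $n\ge0$ there are Lipschitz functions $U_n$ and fields $F_n$, supported in $\{|x|_\infty\le\frac14\}$, such that:

1. $\operatorname{div}A(\nabla U_n)=\operatorname{div}F_n$, and $\nabla U_n=e_1$ on $\{|x|_\infty<\frac18\}$;
2. $F_n=\sum_ic_i1_{K_i}$ with disjoint cubes $K_i$, where $|c_i|\le C\kappa^{nm}$ and $\sum\ell(K_i)^{d-\gamma}\le C\kappa^{-nq}$;
3. $\int|\nabla U_n|^p\le C\kappa^{n(p-q)}$.

*Proof.* Let $\chi=(\frac14-|x|_\infty)_+$ and $\phi_i=\max\{-\chi,\min\{x_i,\chi\}\}$. Start from
$$U_0=\phi_1,\qquad Q_0=(\partial_2\phi_2,-\partial_1\phi_2,0,\dots,0).$$
Then $\operatorname{div}Q_0=0$, and $\nabla U_0=Q_0=e_1$ for $|x|_\infty<\frac18$. As in Lemma 4, decompose $\{\frac18<|x|_\infty<\frac14\}$, up to a null set, into cubes on which $(\nabla U_0,Q_0)$ is constant and $\sum\ell^{d-1/2}<\infty$. These constants have a common level $\tau_0$.

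Apply Lemma 5 in every cube, and repeat in all resulting cubes. After $n$ rounds we obtain $U_n$ and a divergence-free $Q_n$. Put $F_n=A(\nabla U_n)-Q_n$. Properties 1 and 2 follow by induction.

The union $E_i$ of the cubes of round $i$ satisfies $|E_i|\le C\kappa^{-iq}$. We have $|\nabla U_n|\le C\kappa^i$ on $E_i\setminus E_{i+1}$ for $i<n$, and $|\nabla U_n|\le C\kappa^n$ on $E_n$. Summing gives property 3. ∎

*Proof of Theorem 1(a).* Choose $\nu\in(\mu,\mu_*)$ such that
$$\vartheta_0:=\frac{1/\nu-1/p'}{1/\mu-1/p'}<\vartheta .$$
Apply Proposition 6 with $q=m\nu$, and set $\lambda_0=\gamma/\mu$. Given $\lambda<\lambda_0$, choose $\lambda_1\in(\lambda,\lambda_0)$ with $\vartheta_0\lambda_1<\vartheta\lambda$. Choose integers $n_j$ such that $M_j=\kappa^{n_j}$ satisfies $M_j^{q(1/\mu-1/p')}\asymp2^{j\lambda_1}$. Then
$$\delta_j:=M_j^{q/p-1}\asymp2^{-j\vartheta_0\lambda_1/m}.$$
Define
$$u=\sum_j\sum_{k\in\Lambda_j}\delta_j2^{-j}U_{n_j}(2^jx-k),\qquad F=\sum_j\sum_{k\in\Lambda_j}\delta_j^mF_{n_j}(2^jx-k).$$
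The summands have disjoint supports, and
$$\int|\nabla u|^p+\int|F|^{p'}\le C\sum_jv_j\delta_j^pM_j^{p-q}=C\sum_jv_j<\infty .$$
Hence $u\in W^{1,p}$ is a solution with $f=-\operatorname{div}F\in W^{-1,p'}$.

*Regularity of $f$.* Write $F=\sum c_i1_{K_i}$ with disjoint cubes of sides $\ell_i$. At each point at most two terms of $\Delta_hF=\sum c_i\Delta_h1_{K_i}$ are nonzero. Since $\lambda_1\mu<\gamma<1$,
$$\|\Delta_hF\|_\mu^\mu\le C\sum_i|c_i|^\mu\ell_i^d\min\Big\{1,\frac{|h|}{\ell_i}\Big\}\le C|h|^{\lambda_1\mu}\sum_jv_j\,2^{j\lambda_1\mu}\delta_j^{m\mu}M_j^{m\mu-q}.$$
Now $\delta_j^{m\mu}M_j^{m\mu-q}=M_j^{-q\mu(1/\mu-1/p')}\asymp2^{-j\lambda_1\mu}$, so the last sum converges. Thus $F\in B^{\lambda_1}_{\mu,\infty}\subset B^\lambda_{\mu,r}$ for every $r$.

*Irregularity of $u$.* Take $\phi\in C_c^\infty(\{|x|_\infty<\frac1{32}\})$ with $\int\phi=1$. Put $\psi=\phi-\phi(\cdot-\frac38e_1)$, which has mean zero.

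Suppose $|2^jx-k|_\infty<\frac1{32}$ with $k\in\Lambda_j$. In the convolution with $\psi_j$ at $x$, the first bump sees only points where $\nabla u=\delta_je_1$. The second sees only points of the same cube where $\nabla u=0$. Therefore
$$\|\psi_j*\partial_1u\|_\rho\ge c\,\delta_jv_j^{1/\rho},\qquad\|\psi_j*A(\nabla u)\|_\rho\ge c\,\delta_j^mv_j^{1/\rho}.$$
The sequence $2^{j\vartheta\lambda/m}\delta_j$ grows exponentially, so (F2) gives both assertions. ∎

*Failure of Theorem 3 below $q_*$.* Given $q_1\in(m,q_*)$, use Proposition 6 with $q\in(q_1,q_*)$. The field $\nabla U_{n+1}-\nabla U_n$ vanishes off $E_n$ and is bounded by $C\kappa^n$. So $U_n$ converges in $W^{1,q_1}$, while $F_n\to0$ in $L^1$. The limit $U$ is nonzero and compactly supported, and $\operatorname{div}A(\nabla U)=0$. This violates (a). It also violates (b), because if $U\in W^{1,p}$, testing with $U$ gives $U=0$.

## 3. A div–curl inequality and the proof of Theorem 3

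A *periodic pair* is a pair $(P,Q)$ of mean-zero $L^2$ vector fields on a flat torus, with $P$ a gradient and $\operatorname{div}Q=0$. Every periodic pair satisfies $\int P\cdot Q=0$.

**Lemma 7 (truncation).** For every periodic pair $(P,Q)$ there are a periodic pair $(\tilde P,\tilde Q)$ and a measurable set $\Sigma$ such that
$$(\tilde P,\tilde Q)=(P,Q)\ \text{ a.e. off }\Sigma,\qquad|\tilde P-\tilde Q|\le1\ \text{ a.e.},\qquad\int_\Sigma(1-|P-Q|)\le0 .$$

*Proof.* Let $Y=P-Q$. Minimize
$$\int\Big(\tfrac12|\nabla w|^2+|w|-Y\cdot w\Big)$$
over periodic vector fields $w\in H^1$. The functional is convex and continuous. It is coercive because $Y$ has mean zero. A minimizer satisfies $-\Delta w+g=Y$, where $|g|\le1$ and $g=w/|w|$ on $\Sigma:=\{w\ne0\}$. In particular $w\in H^2$, so $D^2w=0$ a.e. off $\Sigma$. Set
$$\tilde P=P+\nabla\operatorname{div}w,\qquad\tilde Q=Q+\nabla\operatorname{div}w-\Delta w .$$
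This is a periodic pair. It agrees with $(P,Q)$ off $\Sigma$, and $\tilde P-\tilde Q=g$.

Integration by parts gives $\int(-\Delta w)\cdot w\,(|w|^2+\varepsilon)^{-1/2}\ge0$. Letting $\varepsilon\to0$ yields $\int_\Sigma(Y-g)\cdot g\ge0$. Hence $\int_\Sigma|Y|\ge|\Sigma|$. ∎

With $t$ the maximizer in (1), put
$$y=t^{(m-1)/2},\qquad\beta=\frac1{1+ty},\qquad\alpha=y\beta,\qquad z=(1-ty)\beta,$$
$$M(q)=\frac1q\Big(\frac p2+\frac{m-1}4\Big(z+\frac1z\Big)\Big),\qquad L(q)=\frac{(m-1)\alpha\beta}{z\,(p-q)} .$$

**Lemma 8.** For all $s\ge0$,
$$1-M(q_*)-|\alpha s-\beta s^m|+L(q_*)s^p\ge0 .$$

*Proof.* We have $t^m=ty^2$, and the critical point equation for $t$ reads $m=\frac{1+ty^2}{y(1+t)}$. Consequently
$$q_*=\frac{1+ty}{y(1+t)},\qquad p=q_*(1+y),\qquad m-1=q_*z(1-y).$$
With $k=(1-y)\beta$, these identities give
$$L(q_*)=\beta k,\qquad 1-M(q_*)=\tfrac14(1-y)(1-z^2)=\beta kty .$$
So we must show that
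$$g_\pm(s):=k(ty+s^p)\pm(ys-s^m)\ge0 .$$
Using $kp=\frac{1-y^2}{y(1+t)}$, we compute
$$g_+(1)=0,\qquad g_+'(1)=kp+y-m=0,$$
$$g_-(t)=0,\qquad g_-'(t)=kp\,ty^2-y+my^2=0 .$$
The function $g_-$ is convex, hence nonnegative.

The coefficients of $1,s,s^m,s^p$ in $g_+$ have signs $+,+,-,+$. By Descartes' rule of signs for real exponents, $g_+$ has at most two positive zeros, counted with multiplicity. Its only zero is therefore the double zero at $1$. Since $g_+(0)>0$, we get $g_+\ge0$. ∎

For the rest of this section fix $q\in(q_*,p)$ and put $\nu=q/m$. Call $(P,Q)$ *admissible* if $P\in L^q(\mathbb R^d)$ is curl-free and $Q\in L^\nu(\mathbb R^d)$ is divergence-free. Write $N=|P|+|Q|^{1/m}$.

**Proposition 9.** There are $c_0,C_0>0$ such that, for every $T>0$, the function
$$\Phi_T(P,Q)=\min\Big\{T^{q-p}\max\{P\cdot Q,-C_0T^p\},\ \ c_0(T^q+N^q)-C_0|A(P)-Q|^\nu\Big\}$$
satisfies $\int\Phi_T(P,Q)\,dx\le0$ for all admissible pairs.

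*Proof.* The function $\Phi_T$ is continuous. It equals $T^{q-p}P\cdot Q$ when $N/T$ is small, and it follows that $|\Phi_T|\le CN^q$ everywhere. By (F4) we may therefore assume that $Z=(P,Q)$ is smooth and compactly supported. We regard $Z$ as a periodic pair on a large torus.

*Step 1: successive truncations.* Let $\kappa>1$, to be chosen depending only on $p$ and $q$. For $k\ge0$ put
$$\tau_k=T\kappa^k,\qquad Y_k(P,Q)=\frac{\alpha P}{\tau_k}-\frac{\beta Q}{\tau_k^m}.$$
Choose $n$ with $|Y_k(Z)|\le1$ for all $k\ge n$. For those $k$ put $Z_k=Z$ and $\Sigma_k=\emptyset$.

For $k=n-1,\dots,0$, apply Lemma 7 to $(\alpha P_{k+1}/\tau_k,\ \beta Q_{k+1}/\tau_k^m)$ and undo the scaling. This gives periodic pairs $Z_k=(P_k,Q_k)$ and sets $\Sigma_k$ with
$$Z_k=Z_{k+1}\text{ off }\Sigma_k,\qquad|Y_k(Z_k)|\le1,\qquad\int_{\Sigma_k}(1-|Y_k(Z_{k+1})|)\le0 .$$
Let $O_k=\bigcup_{i\ge k}\Sigma_i$ and $S_k=\Sigma_k\setminus O_{k+1}$. Then $Z_k=Z$ off $O_k$, and
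$$\int_{S_k}(1-|Y_k(Z)|)\le\int_{O_{k+1}}(|Y_k(Z_{k+1})|-1)_+ .\tag{3}$$

*Step 2: one level.* Write $\hat P=\alpha P_{k+1}/\tau_{k+1}$ and $\hat Q=\beta Q_{k+1}/\tau_{k+1}^m$. Then $|\hat P-\hat Q|\le1$, and
$$Y_k(Z_{k+1})=\frac{\kappa+\kappa^m}2(\hat P-\hat Q)-\frac{\kappa^m-\kappa}2(\hat P+\hat Q).$$
Moreover,
$$|\hat P+\hat Q|\le\frac z2+\frac{|\hat P+\hat Q|^2}{2z}\le\frac z2+\frac{1+4\hat P\cdot\hat Q}{2z}.$$
Hence $(|Y_k(Z_{k+1})|-1)_+\le a_\kappa+b_\kappa\tau_{k+1}^{-p}P_{k+1}\cdot Q_{k+1}$, where
$$a_\kappa=\frac{\kappa+\kappa^m}2-1+\frac{\kappa^m-\kappa}4\Big(z+\frac1z\Big),\qquad b_\kappa=\frac{(\kappa^m-\kappa)\alpha\beta}z .$$
Since $\int P_{k+1}\cdot Q_{k+1}=0$ and $Z_{k+1}=Z$ off $O_{k+1}$, inequality (3) gives
$$\int_{S_k}(1-|Y_k(Z)|)+b_\kappa\tau_{k+1}^{-p}\int_{O_{k+1}^c}P\cdot Q\le a_\kappa|O_{k+1}|\qquad(k\ge0).\tag{4}$$

*Step 3: summation.* Multiply (4) by $\tau_k^q$ and sum over $k\ge0$. The sums converge absolutely, because $q<p$ and $O_n=\emptyset$. A point of $S_j$ lies in $O_{k+1}$ exactly when $k<j$. Also,
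$$\sum_{0\le k<j}\tau_k^q\le\frac{\tau_j^q}{\kappa^q-1},\qquad\sum_{k\ge j}\tau_k^q\tau_{k+1}^{-p}=\frac{\tau_j^{q-p}}{\kappa^p-\kappa^q}.$$
With $M_\kappa=a_\kappa/(\kappa^q-1)$ and $L_\kappa=b_\kappa/(\kappa^p-\kappa^q)$, we obtain
$$\sum_{j\ge0}\int_{S_j}\tau_j^q\,\Psi\Big(\frac P{\tau_j},\frac Q{\tau_j^m}\Big)+L_\kappa T^{q-p}\int_{O_0^c}P\cdot Q\le0,\tag{5}$$
where
$$\Psi(P,Q)=1-M_\kappa-|\alpha P-\beta Q|+L_\kappa P\cdot Q .$$

As $\kappa\downarrow1$, we have $M_\kappa\to M(q)<M(q_*)$ and $L_\kappa\to L(q)>L(q_*)$. By Lemma 8 we can fix $\kappa$ so that $\Psi(\xi,A(\xi))$ is bounded below by a positive constant.

*Step 4: conclusion.* On $S_j$ we have $|Y_{j+1}(Z)|\le1$ and $|Y_{j+2}(Z)|\le1$. Since $m\ne1$, these two bounds imply $N\le C\tau_j$. In the same way, $N\le CT$ on $O_0^c$.

Thus the arguments of $\Psi$ in (5) lie in a fixed compact set. By continuity, $\Psi(\xi,\zeta)\ge c-C|A(\xi)-\zeta|^\nu$ on that set. The integrand on $S_j$ is therefore at least
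$$c\tau_j^q-C|A(P)-Q|^\nu\ge c'(T^q+N^q)-C|A(P)-Q|^\nu .$$
On $O_0^c$ we have $P\cdot Q\ge-CT^p$. Dividing (5) by $L_\kappa$ proves the proposition. ∎

Put $\Theta_T(s)=\min\{T^{q-p}s^p,s^q\}$. The constants below do not depend on $T$.

**Corollary 10.** Let $(P,Q)$ be admissible, and let $V$ be a measurable field with $|V|\le T$. Define $h\ge0$ by $h^m=|A(V+P)-A(V)-Q|$. Then
$$\int\Theta_T(|P|)\le C\int\Theta_T(h).$$

*Proof.* Multiplying $T$ by a constant changes $\Theta_T$ by a bounded factor. So we may assume $|V|\le\varepsilon T$ with $\varepsilon$ small and fixed. It suffices to show that both entries in the definition of $\Phi_T$ are at least $c\Theta_T(|P|)-C\Theta_T(h)$.

By (F3), $|A(P)-Q|\le h^m+C(|V||P|^{m-1}+|V|^m)$. Hence the second entry is at least
$$\tfrac{c_0}2(T^q+|P|^q)-Ch^q\ge\tfrac{c_0}2|P|^q-C'\Theta_T(h).$$

For the first entry, (F3) and Young's inequality give $P\cdot Q\ge c|P|^p-Ch^p$. This suffices if $h\le T$, or if $|P|\ge C_1h$ with $C_1$ large. In the remaining case $T<h$ and $|P|<C_1h$. The first entry is then at least $-C_0T^q\ge|P|^q-Ch^q$, and $h^q=\Theta_T(h)$. ∎

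**Lemma 11 (localization).** Let $B$ be a ball, and let $u\in W^{1,q}(B)$ and $F\in L^\nu(B)$ satisfy $\operatorname{div}A(\nabla u)=\operatorname{div}F$. Let $P_0\in\mathbb R^d$, and let $\eta\in C_c^\infty(B)$ with $0\le\eta\le1$. Put
$$w=u-P_0\cdot x-\text{const},\qquad W=A(\nabla u)-A(P_0)-F,\qquad\Gamma=\mathcal B(W\cdot\nabla\eta^m).$$
Then for all $T>0$ with $T\ge|P_0|$,
$$\int\Theta_T(|\nabla(\eta w)|)\le C_\eta\int_B\Theta_T(g^{1/m}),\qquad g=|F|+|\Gamma|+|w|^m+|P_0|^{m-1}|w| .$$

*Proof.* The pair $P=\nabla(\eta w)$, $Q=\eta^mW-\Gamma$, extended by zero, is admissible. Apply Corollary 10 with $V=\eta P_0$. By homogeneity of $A$,
$$A(V+P)-A(V)-Q=A(\eta\nabla u+w\nabla\eta)-A(\eta\nabla u)+\eta^mF+\Gamma .$$
The difference of the first two terms on the right is at most $C(|P_0|+|P|+|w|)^{m-1}|w|$ in norm. So $h\le\varepsilon|P|+C_\varepsilon g^{1/m}$. The function $\Theta_T$ is doubling, and $\Theta_T(\varepsilon s)\le\varepsilon^q\Theta_T(s)$ for $\varepsilon\le1$. The term $\varepsilon|P|$ can therefore be absorbed. ∎

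*Proof of Theorem 3.* For (a), apply Corollary 10 to $(\nabla u,A(\nabla u)-F)$ with $V=0$, and let $T\to0$.

For (b), apply Lemma 11 with $P_0=0$. Put $q_1=\min\{p,qd/(d-1)\}$. Sobolev's embedding gives $g^{1/m}\in L^{q_1}$. If $q_1<p$, integrate the estimate against $T^{q_1-q-1}dT$, using
$$\int_0^\infty\Theta_T(s)\,T^{q_1-q-1}\,dT=\Big(\frac1{q_1-q}+\frac1{p-q_1}\Big)s^{q_1}.$$
If $q_1=p$, multiply the estimate by $T^{p-q}$ and let $T\to\infty$. In both cases $u\in W^{1,q_1}_{\rm loc}$. Finitely many repetitions reach $p$. ∎

## 4. Proof of Theorem 1(b) and (c)

Fix $\nu\in(\mu_*,p')$ and $q=m\nu$. For a vector field $H$ write
$$[H]_*=\|\nabla H\|_{L^2(B_{1/4})}+[H]_{C^{\beta_0}(B_{1/4})}.$$

**Lemma 12.** If $v$ is $p$-harmonic in $B_1$ and $c\in\mathbb R^d$, then $[A(\nabla v)]_*\le C\|A(\nabla v)-c\|_{L^1(B_1)}$.

*Proof.* Call the last norm $e$, and let $\delta_0>0$ be small. If $e\ge\delta_0|c|$, then $\|\nabla v\|_{L^m}^m\le Ce$. The claim follows from (F5) and the chain rule.

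Otherwise scale so that $|c|=1$. Then $A(c)=c$, and $\|\nabla v-c\|_{L^1}\le Ce$ by (F3). For small $\delta_0$, the Hölder bound in (F5) forces $|\nabla v-c|\le\frac12$ on $B_{3/4}$. There $w=v-c\cdot x$ solves
$$\Delta w+(p-2)|\nabla v|^{-2}D^2w(\nabla v,\nabla v)=0 .$$
This equation is uniformly elliptic, with uniformly Hölder coefficients. Interior Schauder estimates and Poincaré's inequality give $\|D^2v\|_{L^\infty(B_{1/4})}\le Ce$, which implies the claim. ∎

**Lemma 13 (compactness).** Suppose $u_k\rightharpoonup u$ in $W^{1,q}(B_1)$, $F_k\to0$ in $L^\nu(B_1)$, and $\operatorname{div}A(\nabla u_k)=\operatorname{div}F_k$. Then $u$ is $p$-harmonic, and a subsequence converges to $u$ in $W^{1,q}_{\rm loc}(B_1)$.

*Proof.* Pass to a subsequence such that $Q_k=A(\nabla u_k)-F_k\rightharpoonup Q$ in $L^\nu$ and $\nabla u_k$ generates a Young measure $(\pi_x)$. Put $P=\nabla u$. For $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$, consider the admissible pairs
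$$\tilde P_k=\nabla(\eta(u_k-u)),\qquad\tilde Q_k=\eta^m(Q_k-Q)-\mathcal B\big((Q_k-Q)\cdot\nabla\eta^m\big).$$
By Rellich's theorem they differ from $\big(\eta(\nabla u_k-P),\ \eta^m(A(\nabla u_k)-Q)\big)$ by $o(1)$ in $L^q\times L^\nu$.

Use Proposition 9 with an exponent $q_0\in(q_*,q)$. The integrands are then equi-integrable, so in the limit
$$\iint\Phi_T\big(\eta(\xi-P),\ \eta^m(A(\xi)-Q)\big)\,d\pi_x(\xi)\,dx\le0 .$$
Let $\eta$ tend a.e. to the indicator of an arbitrary measurable set. We find that for a.e. $x$ and all $T\in\mathbb N$,
$$\int\Phi_T(\xi-P,\ A(\xi)-Q)\,d\pi_x(\xi)\le0 .$$

Fix such an $x$. We have $|A(\xi-P)-A(\xi)+Q|\le C_x(1+|\xi|^{m-1})$. So for large $T$ the second entry of $\Phi_T$ is at least $c_0T^{q_0}/2$ for all $\xi$. Thus
$$\int\min\{(\xi-P)\cdot(A(\xi)-Q),\ c_0T^p/2\}\,d\pi_x\le0 .$$
The integrand is bounded below, so we may let $T\to\infty$. Since $\pi_x$ has barycentre $P$, we may then replace $Q$ by $A(P)$. By (F3), $\pi_x=\delta_P$.

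Hence $\nabla u_k\to\nabla u$ in measure and $Q=A(\nabla u)$. By Theorem 3(b), $u$ is $p$-harmonic. In particular $\nabla u$ is locally bounded.

On the support of $\eta$, the field $A(\nabla u_k-\nabla u)-A(\nabla u_k)+A(\nabla u)$ is bounded by $C(1+|\nabla u_k|^{m-1})$ and tends to zero in measure. It therefore tends to zero in $L^\nu$. So $A(\tilde P_k)-\tilde Q_k\to0$ in $L^\nu$, and Theorem 3(a) gives $\tilde P_k\to0$ in $L^q$. ∎

**Lemma 14 (approximation).** There is $C_1$ such that for each $\varepsilon>0$ there is $\delta>0$ with the following property. Let $u\in W^{1,q}(B_1)$ satisfy $\operatorname{div}A(\nabla u)=\operatorname{div}F$. Let $c\in\mathbb R^d$ and $E=\|A(\nabla u)-c\|_{L^\nu(B_1)}$. If $\|F\|_{L^\nu(B_1)}\le\delta E$, then some field $H$ satisfies
$$[H]_*\le C_1E,\qquad\|A(\nabla u)-H\|_{L^\nu(B_{1/4})}\le\varepsilon E .$$

*Proof.* The case $E=0$ is trivial. Consider any sequence of data with $\|F\|_\nu=o(E)$, and suppress the index. It suffices to find, along a subsequence, fields $H$ with $[H]_*\le C_1E$ and error $o(E)$, where $C_1$ is independent of the sequence. The equation is invariant under $(u,F)\mapsto(su,s^mF)$ for $s>0$.

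*Case 1: $|c|/E$ is bounded.* Normalize $E=1$ and $\int u=0$. By Lemma 13, a subsequence of the fluxes converges in $L^\nu_{\rm loc}$ to $H=A(\nabla v)$, with $v$ $p$-harmonic. We may assume $c\to c_\infty$. Then $\|H-c_\infty\|_{L^\nu(B_1)}\le1$, and Lemma 12 applies.

*Case 2: $|c|/E\to\infty$.* Normalize $|c|=1$, so that $E\to0$. Use Lemma 11 with $P_0=c$, $T=1$, $\int w=0$, and $\eta=1$ on $B_{3/4}$. By (F3),
$$\|\nabla w\|_\nu+\|\nabla w\|_q^m\le CE .$$
With $b=\min\{p',\nu d/(d-1)\}>\nu$, Sobolev's embedding gives $\|w\|_b+\|\Gamma\|_b\le CE$. Ehrling's inequality $\|w\|_q\le\varepsilon'\|\nabla w\|_q+C_{\varepsilon'}\|w\|_\nu$, together with $m>1$, gives $\|w\|_q^q=o(E^\nu)$.

Now $\Theta_1(s^{1/m})=\min\{s^{p'},s^\nu\}$ is at most $s^b$ and at most $s^\nu$. So Lemma 11 yields
$$\int_{B_{3/4}}\Theta_1(|\nabla w|)\le C\big(\|F\|_\nu^\nu+E^b+\|w\|_q^q\big)=o(E^\nu).$$

Let $\mathbb A=DA(c)$, a symmetric matrix with eigenvalues $1$ and $m$. Put $\mathcal R=A(\nabla u)-c-\mathbb A\nabla w$. For every $\varepsilon'>0$,
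$$|\mathcal R|^\nu\le\varepsilon'|\nabla w|^\nu+C_{\varepsilon'}\Theta_1(|\nabla w|).$$
Thus $\|\mathcal R\|_{L^\nu(B_{3/4})}=o(E)$. Linear Calderón–Zygmund theory gives a function $w_1$ with
$$\operatorname{div}(\mathbb A\nabla w_1)=\operatorname{div}\big((F-\mathcal R)1_{B_{3/4}}\big),\qquad\|\nabla w_1\|_\nu=o(E).$$
Then $w-w_1$ solves the homogeneous constant-coefficient equation in $B_{3/4}$. So $H=c+\mathbb A\nabla(w-w_1)$ satisfies $[H]_*\le CE$. Finally, $A(\nabla u)-H=\mathbb A\nabla w_1+\mathcal R$ is $o(E)$ in $L^\nu(B_{1/4})$. ∎

*Proof of Theorem 1(b).* Take $\nu\in(\mu_*,\min\{\mu,p'\})$. The statement is local, so assume $f=-\operatorname{div}F$ on $B_{4R_0}\Subset\Omega$, with $F\in B^\lambda_{\mu,r}(\mathbb R^d)$. Put $G=A(\nabla u)$ and
$$\operatorname{osc}_G(x,R)=\inf_c\|G(x+R\,\cdot)-c\|_{L^\nu(B_1)} .$$
Let $\sigma=1$ if $\mu\le2$, and $\sigma=2/\mu+\beta_0(1-2/\mu)$ otherwise. Then $\lambda<\sigma\le1$.

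*Decay at one scale.* Let $0<\theta<\frac18$. For any field $H$, Poincaré's inequality and $\nu<2$ give
$$\|\operatorname{osc}_H(\cdot,\theta)\|_{L^2(B_{1/8})}\le C\theta[H]_* .$$
The corresponding $L^\infty$ norm is at most $C\theta^{\beta_0}[H]_*$. Hence the $L^\mu$ norm is at most $C\theta^\sigma[H]_*$.

We claim that whenever $B_R(x)\subset B_{4R_0}$,
$$\|\operatorname{osc}_G(x+R\,\cdot,\theta R)\|_{L^\mu(B_{1/8})}\le C\theta^\sigma\operatorname{osc}_G(x,R)+C_\theta\operatorname{osc}_F(x,R),\tag{6}$$
with $C$ independent of $\theta$. Scale to $x=0$, $R=1$, and subtract the optimal constant from $F$. On $B_{1/8}$,
$$\operatorname{osc}_G(\cdot,\theta)\le\operatorname{osc}_H(\cdot,\theta)+\theta^{-d/\nu}\|G-H\|_{L^\nu(B_{1/4})}.$$
Take $\delta$ from Lemma 14 for $\varepsilon=\theta^{1+d/\nu}$. If $\operatorname{osc}_F(0,1)\le\delta\operatorname{osc}_G(0,1)$, use the field $H$ from that lemma. Otherwise let $H$ be the optimal constant for $G$. In both cases (6) follows.

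*Iteration.* Put
$$R_k=\theta^kR_0,\qquad D_k=B_{R_0+2R_k},\qquad a_k=\|\operatorname{osc}_G(\cdot,R_k)\|_{L^\mu(D_k)}<\infty .$$
Take the $L^\mu(D_k)$ norm of (6) in $x$, with $R=R_k$. We have $D_{k+1}\subset D_k+R_kx'$ for $|x'|<\frac18$. Fubini's theorem, and Jensen's inequality for the term with $F$, give
$$a_{k+1}\le C\theta^\sigma a_k+C_\theta\sup_{|h|\le R_k}\|\Delta_hF\|_\mu .$$
Fix $\theta$ with $C\theta^{\sigma-\lambda}\le\frac12$. Then $(R_k^{-\lambda}a_k)\in\ell^r$.

Telescoping ball averages at Lebesgue points gives
$$\|\Delta_hG\|_{L^\mu(B_{R_0/2})}\le C\sum_{i\ge k}a_i\qquad\text{for }|h|\le R_k/2 .$$
Thus $G\in B^\lambda_{\mu,r,\rm loc}$. The assertion about $u$ follows from $|\Delta_h\nabla u|^m\le C|\Delta_hG|$. ∎

*Proof of Theorem 1(c).* Since $u\in W^{1,p}_{\rm loc}$, we also have $f\in B^{-1}_{p',\infty,\rm loc}$. Hölder's inequality on the Littlewood–Paley pieces gives
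$$f\in B^{\vartheta\lambda-1}_{\tilde\mu,\infty,\rm loc},\qquad\frac1{\tilde\mu}=\frac\vartheta\mu+\frac{1-\vartheta}{p'} .$$
The condition $0<\vartheta<\vartheta_*(\mu)$ says exactly that $\mu_*<\tilde\mu<p'$. Apply (b), and note that $m\tilde\mu>q_*$. ∎

## 5. Proof of Theorem 2

**The example.** Let $V\ne0$ be a smooth field supported in $\{|x|_\infty\le\frac14\}$, and let $(a_j)$ be a bounded nonnegative sequence. Put $g_j=a_j\sum_{k\in\Lambda_j}V(2^jx-k)$ and $g=\sum_jg_j$. We claim that, for $s>0$ and $\rho\ge1$,
$$g\in B^s_{\rho,\tilde r}\iff(2^{js}a_jv_j^{1/\rho})_j\in\ell^{\tilde r}.\tag{7}$$

For an integer $n>s$ we have $\|\Delta_h^ng_j\|_\rho\le Ca_jv_j^{1/\rho}\min\{1,2^j|h|\}^n$. Summing over $j$ and using (F1) proves "$\Leftarrow$".

For "$\Rightarrow$", take $\psi\ne0$ as in (F2), supported in $B_{1/8}$. Then $\psi*V\not\equiv0$, because both Fourier transforms are nonzero entire functions. On a cube of generation $j$, the function $\psi_j*g$ sees only the summand belonging to that cube. So $\|\psi_j*g\|_\rho\ge c\,a_jv_j^{1/\rho}$, and (F2) applies. This direction also holds for $\rho<1$.

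Now let
$$\phi(\tau)=\exp\Big(-\frac1{(\tau-\frac18)(\frac14-\tau)}\Big)\quad\text{on }(\tfrac18,\tfrac14),$$
extended by zero, and put $U(x)=-\int_{|x|}^\infty\phi$. Both $\nabla U$ and $A(\nabla U)=\phi(|x|)^m\,x/|x|$ are smooth and supported in $\{|x|\le\frac14\}$. Define
$$u=\sum_j\sum_{k\in\Lambda_j}\delta_j2^{-j}U(2^jx-k),\qquad\delta_j^m=2^{-j\lambda}v_j^{1/r-1/\mu}.$$
Apply (7) to $\nabla u$ with $a_j=\delta_j$, and to $A(\nabla u)$ with $a_j=\delta_j^m$. For real $e$, the sequence $(v_j^e)$ lies in $\ell^{\tilde r}$ if and only if $e\ge1/\tilde r$. This gives both characterizations in the theorem. In particular $A(\nabla u)\in B^\lambda_{\mu,r}$, so $f\in B^{\lambda-1}_{\mu,r}$.

The example also reproves $\mathfrak s(\lambda,\mu)\le\lambda/m$ for all $1\le\mu\le\infty$.

**The converse.** By Theorem 1(b), it suffices to apply the next lemma to a cut-off of $A(\nabla u)$.

**Lemma 15.** Let $G\in B^\lambda_{\mu,r}$ have compact support, with $0<\lambda<1$ and $1\le\mu<\infty$. Let $1\le\rho\le m\mu$. Then $g=A^{-1}(G)$ lies in $B^{\lambda/m}_{\rho,\tilde r}$, where
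$$\frac1{\tilde r}=\frac1{mr}+\frac1\tau,\qquad\frac1\tau=\frac1\rho-\frac1{m\mu}.$$

*Proof.* Clearly $g\in L^\rho$. If $\rho=m\mu$, use $|\Delta_hg|^m\le C|\Delta_hG|$. So assume $1\le\tau<\infty$ and $G\ne0$. Define
$$n_k=\sum_{i\in\mathbb Z}2^{-|i-k|/2}\,\big|\{2^{-i-1}<|G|\le2^{-i}\}\big|,$$
$$c_j=\sum_{i\ge0}2^{-\lambda|i-j|/2}\,2^{i\lambda}\sup_{|h|\le2^{-i}}\|\Delta_hG\|_\mu .$$
Then $(n_k)\in\ell^1$ and $(c_j)\in\ell^r$. The sequences $e_k=2^{-k}n_k^{1/\mu}$ and $\varepsilon_j=2^{-j\lambda}c_j$ satisfy
$$e_{k+1}\le2^{-1/2}e_k,\qquad\varepsilon_{j+1}\le2^{-\lambda/2}\varepsilon_j .\tag{8}$$

Fix $|h|\le2^{-j}$. Let $S_k$ be the set where $2^{-k-1}<\max\{|G(x)|,|G(x+h)|\}\le2^{-k}$. Then $|S_k|\le2n_k$, and $\Delta_hg=0$ off $\bigcup S_k$. By (F3), for $0<b\le1$,
$$|\Delta_hg|\le C2^{-k(1/m-b)}|\Delta_hG|^b\qquad\text{on }S_k .$$
If also $b/\mu\le1/\rho$, Hölder's inequality gives
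$$\|\Delta_hg\|_{L^\rho(S_k)}\le C\varepsilon_j^{1/m}n_k^{1/\tau}(\varepsilon_j/e_k)^{b-1/m}.$$
Take $b=1/m\pm\eta$ with $\eta>0$ small, and sum over $k$:
$$2^{j\lambda/m}\sup_{|h|\le2^{-j}}\|\Delta_hg\|_\rho\le Cc_j^{1/m}\sum_k\min\Big\{\frac{\varepsilon_j}{e_k},\frac{e_k}{\varepsilon_j}\Big\}^\eta n_k^{1/\tau}.$$
By (8), the matrix in this sum has bounded row and column sums. It is therefore bounded on $\ell^\tau$. So the right-hand side is the product of a sequence in $\ell^{mr}$ and a sequence in $\ell^\tau$, and it lies in $\ell^{\tilde r}$. ∎
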